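\documentclass[12pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\sL}{\mathscr L}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\F}{\mathbb F}
\newcommand{\hB}{\widehat B}
\newcommand{\hK}{\widehat K}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
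\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Serre's question on rational Galois representations in equal characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Nous caract\'erisons, en rang quelconque, les repr\'esentations galoisiennes semi-simples d'un corps de fonctions, \`a coefficients de m\^eme caract\'eristique, qui proviennent des $\tau$-faisceaux. Nous construisons aussi des syst\`emes compatibles de rang deux qui n'en proviennent pas.
\end{abstract}
\renewcommand{\abstractname}{Abstract}
\begin{abstract}
We characterize, in every rank, the semisimple Galois representations of a global function field, with coefficients of the same characteristic, which come from $\tau$-sheaves. They are those whose Frobenius polynomials are rational and of bounded size and whose ramification grows subexponentially. We also construct compatible systems of rank two, with at most exponential ramification, which do not come from $\tau$-sheaves.
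\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Notations}
Let $k$ be a field with $q$ elements, of characteristic $p$. Unadorned tensor products and degrees of divisors are taken over $k$. Let $\ol X$ be a smooth projective geometrically connected curve over $k$, with function field $K$. Fix a separable closure $K^s$, with Galois group $G_K$. For a closed point $x$, we write $\Fr_x$ for a geometric Frobenius at $x$.

The letter $X$ denotes a non-empty affine open subset of $\ol X$, which we shrink when needed. Put $B=\cO(X)$, $S=\ol X-X$ and $e=\deg S$. For $b\in K^s$, let $\deg b$ be the largest order of a pole of $b$ above $S$, the valuations being normalized to extend those of $K$. Put
\[B_\Delta=\{b\in B:\deg b\le\Delta\},\qquad\text{so that}\qquad \dim_kB_\Delta=e\Delta+O(1).\]
If $U$ is a $k$-vector space, the degree of an element of $K^s\otimes U$ is the largest degree of its coordinates. A function $\eta\ge0$ on the positive integers is \emph{subexponential} if $\log(1+\eta(m))=o(m)$.

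\subsubsection*{Coefficients}
Let $F$ be a global function field containing $k$, and let $v$ be a place of $F$. We write $F_v$ for the completion, $\cO=k_v[[\varpi]]$ for its ring of integers, and also $v$ for its normalized valuation. All divisors of $F$ below are effective, and $\sL(\fd)\subset F$ is the Riemann--Roch space of $\fd$. The product formula gives Liouville's inequality:
\begin{equation}\label{liouville}
v(a)\le\deg\fd\quad\text{for every non-zero }a\in\sL(\fd).
\end{equation}
To \emph{enlarge $F$} is to replace $F$ by a finite extension, separable or not, and $v$ by a place above it. Every finite extension of $F_v$ lies in a completion obtained in this way.

A \emph{$v$-adic representation} is a continuous homomorphism $\rho:G_K\to\GL_r(F_v)$ which is unramified at almost all points. We call it semisimple if it is so over an algebraic closure of $F_v$.

\subsubsection*{$\tau$-sheaves}
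The ring $K\otimes F$ is a Dedekind domain; let $\cK$ be its field of fractions. Put
\[\hB=(B\otimes k_v)[[\varpi]],\qquad \hK^+=(K\otimes k_v)[[\varpi]],\qquad\hK=\hK^+[1/\varpi].\]
Then $\hK$ is a field in which $K\otimes F$ is dense. On all these rings, $\sigma$ denotes the endomorphism which is the $q$-th power on $K$ and the identity on the coefficients.

\begin{defn}
A \emph{$\tau$-sheaf} over $K$ with coefficients in $F$ is a finite projective $K\otimes F$-module $M$ with a $\sigma$-semilinear endomorphism $\tau$ whose linearization is injective. It is \emph{\'etale at $v$} if $M\otimes_{K\otimes F}\hK$ has a basis in which the matrix of $\tau$ lies in $\GL_r(\hK^+)$. Its \emph{realization} $V_v(M)$ is then the space of $\tau$-invariant vectors with coordinates in $(K^s\otimes k_v)((\varpi))$. A $v$-adic representation is \emph{geometric} if, after enlarging $F$, it is isomorphic to some $V_v(M)$.
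\end{defn}

These are the generic fibres of the objects of Taguchi--Wan \cite{TW} and B\"ockle--Pink \cite{BP}. They play the role of motives in this theory, and they include Drinfeld modules and Anderson's $t$-motives \cite{An1}.

\subsection{Rational representations}
Serre \cite[I.2.3]{Se2} asked whether an $\ell$-adic representation whose Frobenius polynomials have rational coefficients comes from geometry, and whether it lies in a compatible system. For abelian semisimple representations of number fields, the link with Hecke characters is provided by transcendence theory \cite{Se2,He}. For function fields and $\ell\ne p$, the answer comes from the Langlands correspondence \cite{La}. We consider function fields with coefficients of characteristic $p$; see Goss \cite{Go} for a discussion of compatible systems and $\tau$-sheaves in this setting.

\begin{defn}
A $v$-adic representation $\rho$ is \emph{rational} if $\det(T-\rho(\Fr_x))\in F[T]$ for almost all $x$. It is moreover \emph{bounded} if there is a divisor $\fd$ of $F$ such that, for almost all $x$, the roots $\alpha$ of this polynomial satisfy
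\[\nu(\alpha)\ge-\fd(\nu)\deg x\]
for every place $\nu$ of $F$ and every extension of $\nu$ to $\ol F$.
\end{defn}

Boundedness corresponds to the integrality and the polynomial growth of Frobenius traces. There is a second condition, which has no content over a number field. Choose a stable lattice $\Lambda$, let $K_m$ be the field cut out by $\Lambda/\varpi^m$, and put
\[\delta_m=\frac{\deg\operatorname{disc}(K_m/K)}{[K_m:K]}.\]

\begin{defn}
We say that $\rho$ has \emph{subexponential ramification} if $m\mapsto\delta_m$ is subexponential.
\end{defn}

This does not depend on $\Lambda$. It is unaffected by enlarging $F$, and it passes to subquotients. Over a number field, the analogue of $\delta_m$ is always $O(m)$, by Hensel's bound for the different. Over $K$, wild ramification allows it to grow arbitrarily fast.

\subsection{Compatible systems which are not geometric}
Geometric representations are rational and bounded after enlarging $F$, and they satisfy $\delta_m=O(m^2)$ (Corollary \ref{necessary}). Our first result shows that rationality is not sufficient, even for a whole compatible system.

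\begin{theo}[\S\ref{examples}]\label{counter}
Let $K=k(\theta)$, $X=\mathbb A^1$, $F=k(t)$ and $A=k[t]$.
\begin{itemize}
\item[$(1)$] There are uncountably many families $(a_x)_{x\in X}$ of elements of $A$, with $\deg_ta_x\le\deg x$, which have the following property. For every prime $v$ of $A$ there is a representation $\rho_v:\pi_1(X)\to\SL_2(A_v)$ such that $\tr\rho_v(\Fr_x)=a_x$ for all $x$ and $\log(1+\delta_m)=O(m)$, but whose semisimplification is not geometric.
\item[$(2)$] There are uncountably many characters $\pi_1(X)\to k[[t]]^*$ which are not geometric, although all their Frobenius values lie in $A$ and $\delta_m=O(m^2)$.
\end{itemize}
\end{theo}

\begin{remark}
The proof of (1) fixes finitely many Frobenius elements at each step. This idea is taken from Khare--Larsen--Ramakrishna \cite{KLR}, who use infinitely many ramified primes where we use wild ramification at one point.
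\end{remark}

\subsection{The twisted traces}
To a $v$-adic representation one attaches a module $N=\hB^r$ with a Cartier operator $\kappa$ (\S\ref{cartier}). By Anderson's trace formula, the trace of $\kappa^l\circ b$ on $N$ is, up to sign, the sum of the Frobenius traces over $X(\F_{q^l})$, twisted by the function $b$. If $\rho$ is rational and bounded, this is an element of $F$ of height $O(l)$. We use all these twists at once, as a trace on the non-commutative algebra spanned by the operators $\kappa^l\circ b$.

\subsection{The algebraicity theorem}
We pass from these traces to a $\tau$-sheaf in four steps.

$\bullet$ A point $\xi$ of $X$ determines an operator $u$ in the above algebra, and an idempotent $\pi=\lim u^{j!}$ of finite rank through which evaluation at $\xi$ factors. If the ramification is subexponential, the traces remain rational, with controlled height, when factors $\pi$ are inserted (Proposition \ref{traces}).

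$\bullet$ For an absolutely irreducible representation, these traces define an $F$-structure on $\pi N[1/\varpi]$, after enlarging $F$ (Proposition \ref{form}).

$\bullet$ Cartier operators extract Taylor coefficients. We thus obtain elements of $N$ whose $j$-th Taylor coefficients at $\xi$, in a suitable basis, lie in $F$ and have height $O(\log j)$ (Proposition \ref{taylor}).

$\bullet$ Siegel's lemma shows that these elements generate a module of rank $r$ over $B\otimes F$ (Proposition \ref{rank}). The $\tau$-sheaf is the dual of its generic fibre.

This gives our main result. By Theorem \ref{counter}, boundedness cannot be dropped from it, and ``subexponential'' cannot be weakened to ``at most exponential''.

\begin{theo}\label{main}
A semisimple $v$-adic representation is geometric if and only if it has subexponential ramification and becomes rational and bounded after enlarging $F$.
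\end{theo}

A $\tau$-sheaf is \'etale at almost all places of $F$, and its Frobenius polynomials do not depend on the place. Together with Corollary \ref{necessary}, this gives:

\begin{coro}
Let $\rho$ be semisimple, rational and bounded, with subexponential ramification. Then $\delta_m=O(m^2)$. After enlarging $F$, there is for almost every place $\nu$ of $F$ a $\nu$-adic representation with the same Frobenius polynomials as $\rho$ at almost all points.
\end{coro}

\begin{remark}
The closest earlier result known to us is abelian. B\"ockle \cite{Bo}, extending work of Khare \cite{Kh}, relates strictly compatible systems of abelian residual representations of global fields to Hecke characters. Theorem \ref{main} applies in every rank and uses a single place.

The growth condition on Frobenius matrices that we derive from the ramification is the one under which Wan \cite{Wa} and Taguchi--Wan \cite{TW} obtain the continuation of $L$-functions. The first part of Proposition \ref{resolvent} is essentially their estimate, combined with Dwork's rationality argument \cite{Dw}. We also use Serre's description of the Fredholm resolvent \cite{Se1}, Hida's idempotent \cite{Hi}, and Christol's way of reading Taylor coefficients from Cartier operators \cite{Ch}. The method depends on the trace formula, and says nothing about number fields.
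\end{remark}

\section{Ramification and Frobenius matrices}
\subsection{The Frobenius matrix of a representation}\label{katz}
Let $\tilde B\subset K^s$ be the union of the finite \'etale $B$-algebras contained in $K^s$. If $\Lambda$ is a finite free $\cO$-module with a continuous action of $\pi_1(X)$, put
\[D(\Lambda)=\varprojlim_m(\tilde B\otimes\Lambda/\varpi^m)^{G_K},\]
with $\tau$ induced by the $q$-th power on $\tilde B$. This is an equivalence onto the category of finite projective $\hB$-modules with a $\sigma$-semilinear endomorphism whose linearization is bijective. For $k$-coefficients this is \cite[Prop.~4.1.1]{Ka}, and the action of $\cO$ is carried along by functoriality. The same holds over $K$, and over a residue field $k(x)$.

After shrinking $X$, the module $D(\Lambda)$ is free. In a basis, $\tau$ acts on column vectors by $y\mapsto\Phi\,\sigma(y)$, with $\Phi\in\GL_r(\hB)$. We call $\Phi$ a \emph{Frobenius matrix} of $\rho$, and put
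\[\Phi_l=\Phi\,\sigma(\Phi)\cdots\sigma^{l-1}(\Phi).\]
If $Y$ is the matrix expressing the basis of $D(\Lambda)$ in a basis of $\Lambda$, then $\sigma(Y)=Y\Phi$. On the fibre at $x$, the map $\tau^{\deg x}$ is induced by $\Fr_x$. Hence, if $\deg x$ divides $l$,
\begin{equation}\label{fibre}
\det(T-\Phi_l(x))=\det\bigl(T-\rho(\Fr_x^{\,l/\deg x})\bigr).
\end{equation}

\subsection{Growth of the ramification}
\begin{prop}\label{growth}
\begin{itemize}
\item[$(1)$] After shrinking $X$, there is a Frobenius matrix such that $\deg(\Phi\bmod\varpi^m)=O(m^2(1+\delta_m))$.
\item[$(2)$] If $\Phi$ and $\Phi^{-1}$ have degree at most $\eta(m)$ modulo $\varpi^m$, where $\eta(m)$ is a positive integer, then $\delta_m=O(m\,\eta(m))$.
\end{itemize}
\end{prop}
\begin{proof}
For $s\in S$, let $t_s\in K$ be a uniformizer at $s$. Since $K_m/K$ is Galois, the valuation of its different at any place above $s$ is at most $\delta_m$.

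(1) Shrink $X$ so that $D(\Lambda)$ is free. Let $\cD_m$ be the coherent sheaf on $\ol X$ whose sections over an open set $U$ are the invariant elements of $K^s\otimes\Lambda/\varpi^m$ with coordinates integral over $U$. The reduction $\cD_{m+1}\to\cD_m$ has kernel isomorphic to $\cD_1$, and it is surjective over $X$.

Put $a=\lceil\delta_{m+1}\rceil$. There is an element $\beta\in K_{m+1}$, integral above $s$, with trace $t_s^a$. Let $y$ be a section of $\cD_m$ near $s$, and let $\tilde y\in K_{m+1}\otimes\Lambda/\varpi^{m+1}$ be any lift which is integral above $s$. The sum of the conjugates of $\beta\tilde y$ is a section of $\cD_{m+1}$ near $s$ which lifts $t_s^ay$. So the image of $\cD_{m+1}$ contains $\cD_m(-aS)$.

Choose $\Delta_0$ such that $H^1(\ol X,\cD_1(\Delta S))=0$ for $\Delta\ge\Delta_0$. For such $\Delta$, every global section of $\cD_m(\Delta S)$ lifts to a global section of $\cD_{m+1}((\Delta+a)S)$. Lifting a basis of $D(\Lambda)/\varpi$ step by step, we obtain
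\[\deg(Y\bmod\varpi^m)=O(m(1+\delta_m)).\]
Write $Y=Y_0(1+\varpi Z)$, where $Y_0$ is the constant term in $\varpi$. The geometric series shows that $Y^{-1}$ has degree $O(m^2(1+\delta_m))$ modulo $\varpi^m$. The same bound then holds for $\Phi=Y^{-1}\sigma(Y)$.

(2) Write $\eta=\eta(m)$. Expanded in a $k$-basis of $\cO/\varpi^m$, the equation $\sigma(Y)=Y\Phi$ becomes a system $y_i^q=\sum_j\Psi_{ij}y_j$ in $n=O(m)$ unknowns, where $\Psi$ and $\Psi^{-1}$ have degree at most $\eta$. Substituting $y_i=t_s^{-\eta}y_i'$ makes the system integral at $s$. It then defines a finite flat complete intersection $R$ over the local ring at $s$. Its Jacobian determinant is $J=\pm t_s^{n(q-1)\eta}\det\Psi$, which has valuation at most $nq\eta$.

By a theorem of Tate \cite[Appendix]{MR}, the dual of $R$ for the trace form is $J^{-1}R$. So $J$ lies in the different of the normalization of $R$. An invertible solution $Y$ generates $K_m$, which is therefore a factor of the generic fibre of $R$. Hence $\delta_m\le enq\eta$.
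\end{proof}

\begin{coro}\label{necessary}
If $M$ is a $\tau$-sheaf which is \'etale at $v$, then $V_v(M)$ is rational and bounded, and $\delta_m=O(m^2)$.
\end{coro}
\begin{proof}
By density, we can choose the basis in the definition of ``\'etale at $v$'' inside $M$. The matrix $\Phi$ of $\tau$ then lies in $\GL_r(\cK)\cap\GL_r(\hK^+)$. After shrinking $X$, each entry of $\Phi^{\pm1}$ is a quotient $a/b$ with $a,b\in B\otimes\cO$ and $b$ invertible modulo $\varpi$. It therefore lies in $\hB$ and has degree $O(m)$ modulo $\varpi^m$. Proposition \ref{growth} gives $\delta_m=O(m^2)$.

Shrinking $X$ again, write $M=K\otimes_BM_B$, where $M_B$ is a finite projective $B\otimes F$-module which is stable under $\tau$ and contains the chosen basis. For almost all $x$, this basis gives a basis of the fibre $M_x=k(x)\otimes_BM_B$. By \eqref{fibre}, the Frobenius polynomial at $x$ is then the characteristic polynomial of $\tau^{\deg x}$ on $M_x$. Its coefficients lie in $(k(x)\otimes F)\cap F_v=F$.

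Finally, on a finite set of generators of $M_B$, the map $\tau$ is given by a matrix with entries in $B\otimes\sL(\fd)$, for some $\fd$. The eigenvalues of $\tau^{\deg x}$ on $M_x$ are thus among those of a matrix with entries in $k(x)\otimes\sL(\deg x\cdot\fd)$. This proves boundedness.
\end{proof}

\subsection{Construction of non-geometric representations}\label{examples}
We prove Theorem \ref{counter}. There are only countably many $\tau$-sheaves with coefficients in finite extensions of $F$. So it suffices to construct, in each case, uncountably many examples with the stated properties other than being non-geometric.

\subsubsection{Compatible systems of rank two}
Number the monic primes of $A$ as $v_1,v_2,\dots$. For $h\ge0$, the polynomial $\prod_iv_i^{\lfloor h/(2^i\deg v_i)\rfloor}$ has degree at most $h$. Refine this sequence to a sequence $\fm_0=1,\fm_1,\fm_2,\dots$ in which each quotient $\fm_n/\fm_{n-1}$ is prime. For a fixed $v$, the power $v^m$ divides some $\fm_n$ of degree $O(m)$. Put $R_n=A/\fm_n$ and $\widehat A=\varprojlim R_n$. For a closed point $x$, let $n(x)$ be the largest $n$ with $6\deg\fm_n\le\deg x$.

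We construct compatible matrices $\Phi^{(n)}\in\SL_2(R_n[\theta])$ by induction. We use the fact that, over a finite commutative ring, every element of $\SL_2$ is a product of four elementary matrices.

Suppose that $\Phi^{(n)}$ has been constructed, and let $n(x)=n$. The matrix $\Phi^{(n)}(x)$ defines a representation of the Galois group of $k(x)$, in which $\Fr_x$ acts by an element of $\SL_2(R_n)$. Lift it to $g\in\SL_2(A)$, with entries of degree at most $4\deg\fm_n$. The four matrices
\[g\begin{pmatrix}1&\epsilon\fm_n\\0&1\end{pmatrix}\begin{pmatrix}1&0\\\epsilon'\fm_n&1\end{pmatrix},\qquad\epsilon,\epsilon'\in\{0,1\},\]
do not all have the same trace. Choose one of them, call it $g_x$, and put $a_x=\tr g_x$. Then $\deg_ta_x\le\deg x$. Apply the equivalence of \S\ref{katz} over $k(x)$ to the representation $\Fr_x\mapsto g_x$, and lift the given basis so that its determinant remains $\tau$-invariant. We get a matrix $\Psi_x\in\SL_2(k(x)\otimes\widehat A)$ which lifts $\Phi^{(n)}(x)$ and defines this representation.

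We now choose a lift $\Phi^{(n+1)}$ of $\Phi^{(n)}$ such that $\Phi^{(n+1)}(x)\equiv\Psi_x\bmod\fm_{n+1}$ for all $x$ with $n(x)\le n$. These points are the zeros of a square-free polynomial $\Pi\in k[\theta]$ of degree at most $q^{6\deg\fm_{n+1}}$. Let $v=\fm_{n+1}/\fm_n$.

If $v\nmid\fm_n$, we only have to lift an element of $\SL_2(k_v[\theta]/\Pi)$ to $\SL_2(k_v[\theta])$. Elementary matrices do this in degree at most $4\deg\Pi$. If $v\mid\fm_n$, the kernel $I$ of $R_{n+1}\to R_n$ has square zero. We lift the entries of $\Phi^{(n)}$ and rescale one row to get determinant $1$. We then correct the values at the points $x$ by a factor $1+Z$, with $Z\in\mathfrak{sl}_2(I[\theta])$ of degree less than $\deg\Pi$. In both cases
\[\deg\Phi^{(n+1)}\le3\deg\Phi^{(n)}+4\deg\Pi.\]

Hence $\deg\Phi^{(n)}\le q^{O(\deg\fm_n)}$, and $\Phi^{(n)}$ has the same degree as its inverse. The $v$-component of $\varprojlim\Phi^{(n)}$ is the Frobenius matrix of a representation $\rho_v$ with $\tr\rho_v(\Fr_x)=a_x$ for all $x$. By Proposition \ref{growth}, it satisfies $\log(1+\delta_m)=O(m)$. Since there were at least two choices for each $a_x$, we obtain uncountably many families $(a_x)$. Only countably many of them agree almost everywhere with the traces of a $\tau$-sheaf. This proves (1).

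\subsubsection{Unbounded characters}
Put $h_n=q^{n!}$. For a sequence $\epsilon_n\in\{0,1\}$, consider the character with Frobenius matrix
\[\Phi=1+\sum_{n\ge1}\epsilon_n\,t^{h_n}(\theta^{h_n+1}-\theta^2).\]
Modulo $t^m$, the degree of $\Phi^{\pm1}$ is at most $2m$, so $\delta_m=O(m^2)$. At each closed point the sum is finite, so the Frobenius values are polynomials in $t$. If two sequences first differ at $n$, the quotient of the two characters modulo $t^{h_n+1}$ corresponds to the equation $y^q-y=\pm(\theta^{h_n+1}-\theta^2)$. This equation has no solution in $K$, because $h_n+1$ is prime to $p$. So the characters are pairwise distinct, which proves (2).\qed

\section{The twisted traces}
From now on, $\rho$ is semisimple, rational and bounded, with subexponential ramification. After enlarging $F$, its space is
\[V=\bigoplus_iV_i^{\oplus\mu_i},\]
where the $V_i$ are absolutely irreducible and pairwise non-isomorphic. We shrink $X$ so that the following conditions hold.
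\begin{itemize}
\item[(a)] The representation $\rho$ is unramified on $X$, and the conditions defining ``rational'' and ``bounded'' hold at every point of $X$, with a divisor $\fd$.
\item[(b)] Each $V_i$ has a Frobenius matrix whose degree modulo $\varpi^m$ is subexponential (Proposition \ref{growth}).
\item[(c)] There is a function $\theta\in B$ such that $d\theta$ generates $\Omega^1_B$.
\end{itemize}
We take for $\Phi$ the block diagonal matrix given by (b). We fix a finite field $k'$ with $Q=q^f$ elements and a point $\xi\in X(k')$, and enlarge $F$ so that it contains $k'$. Then $z=\theta-\theta(\xi)\in B\otimes k'$ is a local parameter at $\xi$. The constructions of this section respect the blocks and commute with enlarging $F$.

\subsection{The Cartier operator}\label{cartier}
\subsubsection{Monomials and their traces}
By (c), the elements $1,\theta,\dots,\theta^{q-1}$ form a basis of $B$ over $B^q$. Define $C(\sum_{j<q}b_j^q\theta^j)=b_{q-1}$, and extend $C$ to $\hB$ and $\hK$ by linearity and continuity. We have
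\begin{equation}\label{inversion}
C(\sigma(a)b)=a\,C(b),\qquad b=\sum_{j<q}\theta^j\,\sigma\bigl(C(\theta^{q-1-j}b)\bigr).
\end{equation}
The map $b\,d\theta\mapsto C(b)\,d\theta$ is the Cartier operator relative to $k$. Its expression in a local parameter at the points of $S$ shows that $\deg C(b)\le\deg(b)/q+O(1)$.

Let $N=\hB^r$ be the module of row vectors, and put $N_\Delta=(B_\Delta\otimes\cO)^r$. Define $\kappa:N\to N$ by $\kappa(n)=C(n\Phi)$. For $b\in\hB$ and a column vector $y\in\hK^r$,
\begin{equation}\label{adjoint}
\kappa^l(n)=C^l(n\Phi_l),\qquad b\circ\kappa=\kappa\circ\sigma(b),\qquad\kappa(n)\cdot y=C(n\cdot\tau y).
\end{equation}

\begin{defn}
A \emph{monomial} is an operator $w=\kappa^l\circ b$, with $l\ge1$ and $b\in B\otimes k'$. Its \emph{size} $\ell(w)$ is the least integer $\ell\ge l$ such that $\deg b\le q^\ell$.
\end{defn}

By \eqref{adjoint}, a product of monomials is a monomial, and $\ell(ww')\le\ell(w)+\ell(w')+1$. By (b), there is an increasing subexponential function $\eta$, with values in the positive integers, such that
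\begin{equation}\label{contract}
w(N_\Delta)\subset N_{(\Delta+q^{\ell(w)})/2+\eta(m)}+\varpi^mN
\end{equation}
for all monomials $w$ and all $\Delta\ge0$, $m\ge1$.

Put $\Delta(m,\ell)=2\eta(m)+q^\ell$. If $\Delta\ge\Delta(m,\ell(w))$, then $w$ preserves the finite free $\cO/\varpi^m$-module $N_\Delta/\varpi^m$, and is locally nilpotent on the quotient of $N/\varpi^m$ by it. So the trace of $w$ and the determinant of $1-Tw$ on this module do not depend on $\Delta$. Their limits over $m$ are denoted by $\Tr(w)\in\cO$ and $\det(1-Tw)\in\cO[[T]]$.

\subsubsection{The operator $u$ and the idempotent $\pi$}
Put
\[u=\kappa^f\circ z^{Q-1},\qquad\ell_0=\ell(u).\]
On each finite module $N_\Delta/\varpi^m$ with $\Delta\ge\Delta(m,\ell_0)$, the sequence $u^{j!}$ is eventually equal to an idempotent. So $u^{j!}$ converges pointwise on $N$ to an idempotent $\pi$. Put $W=\pi N$. By \eqref{contract},
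\begin{equation}\label{Wgrowth}
W\subset N_{\Delta(m,\ell_0)}+\varpi^mN\quad\text{for all }m.
\end{equation}
In particular, $W$ is a finite free $\cO$-module.

We define $\Tr$, in the same way as above, for any product of monomials and copies of $\pi$. It is invariant under cyclic permutation of the factors, and $\Tr(\pi a)$ is the trace of $\pi a\pi$ on $W$.

\subsection{The trace formula}
We use Anderson's trace formula in the following form.

\begin{prop}[\cite{An2}; {\cite[Chapter 9]{BP}}]\label{anderson}
Let $R$ be a commutative $k$-algebra and let $G\in\mathrm M_r(B\otimes R)$. Put $G_l=G\,\sigma(G)\cdots\sigma^{l-1}(G)$ and $\kappa_G(n)=C(nG)$. For all large $\Delta$,
\[\det\bigl(1-T\kappa_G\mid(B_\Delta\otimes R)^r\bigr)=\prod_{x\in X}\det\bigl(1-T^{\deg x}G_{\deg x}(x)\bigr)^{-1}.\]
\end{prop}

It is enough to know this when $R$ is a field, because the coefficients of both sides are polynomials in the coordinates of $G$.

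\begin{coro}\label{heights}
\begin{itemize}
\item[$(1)$] For every monomial $w$, we have $\Tr(w)\in\sL(\ell(w)\fd)$.
\item[$(2)$] The coefficient of $T^j$ in $\det(1-Tu)$ lies in $\sL(jf\fd)$.
\end{itemize}
\end{coro}
\begin{proof}
Let $w=\kappa^l\circ b$. Apply the proposition over the ground field $\F_{q^l}$, with $G=b\,\Phi_l$ and $R=\F_{q^l}\otimes\cO/\varpi^m$. Comparing the coefficients of $T$ and using \eqref{fibre}, we get
\[\Tr(w)=-\sum_{\deg x\mid l}\tr_{k(x)/k}(b(x))\,\tr\rho(\Fr_x^{\,l/\deg x}).\]
The first factor of each term lies in $k'$ and the second in $\sL(l\fd)$. This proves (1).

For (2), apply the proposition over $k'$, with $G=z^{Q-1}\Phi_f$ and $R=\cO/\varpi^m$. At a closed point $y$ of $X_{k'}$, the norm of $z^{Q-1}$ down to $k'$ is $0$ or $1$. So
\[\det(1-Tu)=\prod_{z(y)\ne0}\det\bigl(1-T^{[k(y):k']}\rho(\Fr_y)\bigr)^{-1},\]
and (2) follows from (a).
\end{proof}

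\subsection{Rationality of the projected traces}
\subsubsection{The resolvent of $u$}
\begin{prop}\label{resolvent}
\begin{itemize}
\item[$(1)$] The series $\det(1-Tu)$ is a polynomial with coefficients in $F\cap\cO$.
\item[$(2)$] Let $P$ be its reciprocal polynomial, which is monic. For every $\lambda\ge1$ there is a constant $c$ such that $u^jP(u)$ kills $N_\Delta/\varpi^m$ whenever
\[\Delta\ge\Delta(m,\ell_0)\qquad\text{and}\qquad\lambda j\ge m+c\log\Delta.\]
\end{itemize}
\end{prop}
\begin{proof}
Choose a $k$-basis $(e_\alpha)$ of $B^r$ which is adapted to the filtration by the degree, and put $|\alpha|=\deg e_\alpha$. Write $u(e_\beta)=\sum u_{\alpha\beta}e_\alpha$. If $u_{\alpha\beta}$ has valuation $\mu$, then \eqref{contract} gives
\[|\alpha|\le|\beta|/2+\eta'(\mu),\qquad\text{where }\eta'(\mu)=\eta(\mu+1)+q^{\ell_0}.\]
Fix $\lambda$ and put $\gamma=\lambda/\log(4/3)$. Since $\eta'$ is subexponential, there is a $\Delta_0\ge1$ such that $\eta'(\mu)\le\frac14\Delta_0\exp(\mu/\gamma)$ for all $\mu\ge0$. Then
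\[|\alpha|\le\tfrac34\max(|\beta|,\Delta_0)\exp(\mu/\gamma).\]
Put $\omega(\alpha)=\gamma\log\max(|\alpha|,\Delta_0)$. We deduce that
\[v(u_{\alpha\beta})\ge\omega(\alpha)-\omega(\beta)+\begin{cases}\lambda&\text{if }|\alpha|>\Delta_0,\\0&\text{otherwise.}\end{cases}\]
Let $c_0$ be the number of indices with $|\alpha|\le\Delta_0$. A minor of $u$ of size $j$, with rows $I$ and columns $J$, thus has valuation at least
\begin{equation}\label{minor}
\lambda(j-c_0)+\sum_{\alpha\in I}\omega(\alpha)-\sum_{\beta\in J}\omega(\beta).
\end{equation}

The coefficient of $T^j$ in $\det(1-Tu)$ is, up to sign, a sum of principal minors of size $j$. So its valuation is at least $\lambda(j-c_0)$. Take $\lambda>f\deg\fd$. By Corollary \ref{heights} and \eqref{liouville}, this coefficient vanishes for large $j$. This proves (1).

Now let $\lambda$ be arbitrary, and work on $N_\Delta/\varpi^m$. The adjugate of $1-Tu$ is $\det(1-Tu)\sum_jT^ju^j$, and its coefficient of $T^{j+\deg P}$ is $u^jP(u)$. Each entry of this coefficient is a signed sum of minors of $u$ of size $j+\deg P$, whose sets of rows and columns differ by at most one index. By \eqref{minor}, these minors have valuation at least $\lambda(j-c_0)-\gamma\log\max(\Delta,\Delta_0)$. As $\Delta\ge2$, this proves (2).
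\end{proof}

\subsubsection{Inserting the idempotent}
We enlarge $F$ so that $P$ splits in $F$.

\begin{prop}\label{traces}
For every $s\ge1$ there is a divisor $\fd_s$ of $F$ such that, for all monomials $w_1,\dots,w_s$,
\[\Tr(\pi w_1\pi w_2\cdots\pi w_s)\in\sL(\ell\,\fd_s),\qquad\text{where }\ell=\ell(w_1)+\dots+\ell(w_s).\]
\end{prop}
\begin{proof}
We use induction on $s$. All constants and divisors in this proof are independent of the $w_i$. Put $a=w_1\pi w_2\cdots\pi w_s$.

If $s=1$, then $u^ja$ is a monomial of size $O(j+\ell)$. If $s\ge2$, then
\[\Tr(u^ja)=\Tr\bigl(\pi w_2\cdots\pi\,(w_su^jw_1)\bigr)\]
involves $s-1$ copies of $\pi$, and monomials of total size $O(j+\ell)$. By Corollary \ref{heights} in the first case, and by induction in the second, there is a divisor $\fe$ such that
\begin{equation}\label{induction}
\Tr(u^ja),\ \Tr(u^jP(u)a)\in\sL((j+\ell)\fe)\quad\text{for all }j\ge0.
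\end{equation}

Apply Proposition \ref{resolvent} with
\[\lambda=4\deg\fe+2,\qquad m=\lambda j/2,\qquad\Delta=\Delta(m,\ell+\ell_0).\]
We have $\log\Delta\le o(m)+O(\ell)$. So there is an integer $c_1\ge1$ such that its hypothesis holds for all $j\ge j_0:=c_1\ell$. For these $j$,
\[v\bigl(\Tr(u^jP(u)a)\bigr)\ge m>(j+\ell)\deg\fe.\]
By \eqref{induction} and \eqref{liouville}, this trace is zero.

It follows that $g\mapsto\Tr(g(u)u^{j_0}a)$ defines a linear form $\chi$ on $F_v[T]/(P)$. In this algebra $T$ is invertible. The sequence $T^{j!}$ converges in it to the idempotent $\varepsilon$ which corresponds to the roots of $P$ that are $v$-adic units. Since $P$ splits in $F$, we have $\varepsilon\in F[T]/(P)$. Now
\[\Tr(\pi a)=\lim_j\Tr(u^{j!}a)=\chi(\varepsilon T^{-j_0}).\]
The coordinates of $\varepsilon T^{-j_0}$ in the basis $(T^i)_{i<\deg P}$ are obtained by applying the $j_0$-th power of a fixed matrix over $F$ to a fixed vector. So they lie in $\sL(j_0\fe')$, for a fixed divisor $\fe'$. By \eqref{induction}, $\chi(T^i)\in\sL((i+j_0+\ell)\fe)$. As $j_0=c_1\ell$, the proposition follows.
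\end{proof}

\section{The algebraicity theorem}
We write $N_i$ and $W_i=\pi N_i$ for the modules attached to the block $V_i$.

\subsection{Preliminaries}
In the next lemma, $V'$ is any direct sum of copies of the $V_i$. It has dimension $r'$, and $N'$, $W'$ are the corresponding modules. By \S\ref{katz}, a subrepresentation $U\subset V'$ defines a $\tau$-stable subspace $D_U$ of the space $\hK^{r'}$ of column vectors.

\begin{lemma}\label{density}
Let $n_0\in W'$, and suppose that $n_0\cdot D_U\ne0$ for every subrepresentation $U\ne0$. Then the vectors $wn_0$, where $w$ runs over the monomials, span a dense $F_v$-subspace of $N'[1/\varpi]$.
\end{lemma}
\begin{proof}
Let $N''$ be the closure of the $\cO$-span of these vectors. By \eqref{adjoint}, it is a $\hB$-submodule which is stable under $\kappa$. It contains $n_0=\lim u^{j!}n_0$.

Let $D''\subset\hK^{r'}$ be the orthogonal of $N''$. For $y\in D''$ and $n\in N''$, we have $C(\theta^jn\cdot\tau y)=\kappa(\theta^jn)\cdot y=0$ for all $j$. By \eqref{inversion}, $n\cdot\tau y=0$. So $D''$ is stable under $\tau$. The determinants of $\tau$ on $D''\cap(\hK^+)^{r'}$ and on the corresponding quotient of $(\hK^+)^{r'}$ are integral, and their product is a unit. So both are units, and $D''=D_U$ for some subrepresentation $U$. Our hypothesis forces $D''=0$.

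Thus $N''$ has rank $r'$. It therefore contains $\varpi^acN'$, for some $a\ge0$ and some $c\in\hB$ which is non-zero modulo $\varpi$. It then contains
\[\varpi^a\kappa^l(cN')=\varpi^aI_lN',\qquad\text{where }I_l=C^l(c\hB)\text{ is an ideal of }\hB.\]
Choose $l$ such that $q^l$ exceeds the order of every zero of $\ol c=c\bmod\varpi$. If $\ol c$ has order $j$ at a geometric point $\zeta$ of $X$, then $C^l\bigl(\ol c\,(\theta-\theta(\zeta))^{q^l-1-j}\bigr)$ does not vanish at the image of $\zeta$ under the $q^l$-Frobenius. So $I_l$ is the unit ideal modulo $\varpi$, and hence $I_l=\hB$.
\end{proof}

\subsection{The construction of the rational structure}
\subsubsection{The rational structure on $W$}
\begin{prop}\label{form}
Suppose that $p\nmid\mu_i$. After enlarging $F$, there are a basis of $W_i[1/\varpi]$ and a divisor $\fe$ such that, for every monomial $w$, the matrix of $\pi w\pi$ in this basis has its entries in $\sL(\ell(w)\fe)$.
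\end{prop}
\begin{proof}
We first show that the operators $\pi w\pi$ span $\prod_j\End(W_j[1/\varpi])$ over $F_v$. Choose a basis $(n_{j,a})_a$ of each $W_j$. Let $V'$ be the sum of one copy of $V_j$ for each pair $(j,a)$, and put $n_0=(n_{j,a})_{j,a}\in W'$. By Schur's lemma, a non-zero subrepresentation of $V'$ contains some $V_j$, embedded by means of a non-zero family of scalars $(c_a)$. The restriction of $n_0$ to it is $\sum_ac_an_{j,a}\ne0$. So Lemma \ref{density} applies. Applying $\pi$, we see that the vectors $\pi wn_0$ span the finite-dimensional space $W'[1/\varpi]$. This is our claim.

Now project onto $\cE=\prod_{p\nmid\mu_j}\End(W_j[1/\varpi])$. The linear form $\Tr=\sum_j\mu_j\tr_{W_j}$ factors through $\cE$, and the pairing $(a,b)\mapsto\Tr(ab)$ on $\cE$ is non-degenerate. Choose monomials $w_1,\dots,w_n$ such that the $\pi w_j\pi$ give a basis of $\cE$, and let $\cE_F$ be its $F$-span.

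By Proposition \ref{traces} with $s=2$, the Gram matrix of this basis lies in $\GL_n(F)$. The coordinates of an element $\pi w\pi$ are obtained by applying the inverse of this matrix to the vector $(\Tr(\pi w\pi w_j))_j$. So they lie in $\sL(\ell(w)\fe)$, for a suitable divisor $\fe$. In the same way, Proposition \ref{traces} with $s=3$ shows that $\cE_F$ is closed under multiplication.

Thus $\cE_F$ is an $F$-form of the algebra $\cE$. After enlarging $F$, it is a product of matrix algebras over $F$. Its simple modules then give $F$-forms of the simple $\cE$-modules $W_j[1/\varpi]$. Any basis of the form of $W_i[1/\varpi]$ has the required property, with a larger $\fe$.
\end{proof}

We fix an index $i$ with $p\nmid\mu_i$. Until the end of \S\ref{sheaf}, the symbols $r$, $\Phi$, $N$ and $W$ refer to the block $V_i$. Let $W_F$ be the $F$-span of the basis of Proposition \ref{form}, and put
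\[N_F=\sum_ww(W_F)\subset N[1/\varpi],\]
where $w$ runs over the monomials. This is a $B\otimes F$-module which is stable under $\kappa$, and $\pi N_F\subset W_F$.

\subsubsection{Taylor expansions at $\xi$}
Expansion at $\xi$ embeds $\hB$ in $\cO[[z]]$, and $B$ in $k'[[z]]$. On $\cO[[z]]$, the map $\sigma^f$ is $z\mapsto z^Q$. The map $C^f$ sends $z^{Qj+Q-1}$ to $z^j$ and kills the other powers of $z$. Put $h(j)=\lceil\log(j+2)\rceil$.

\begin{prop}\label{taylor}
The $F_v$-span of $N_F$ is dense in $N[1/\varpi]$. Moreover, there is a matrix $Y\in\GL_r(\cO[[z]][1/\varpi])$ with the following property. For every $n\in N_F$ there is a divisor $\fe$ such that
\[nY=\sum_{j\ge0}\iota_j(n)z^j,\qquad\text{with }\iota_j(n)\in\sL(h(j)\fe)^r.\]
\end{prop}
\begin{proof}
Let $\ev:N\to\cO^r$ be the evaluation at $z=0$, and let $\phi\in\GL_r(\cO)$ be the value of $\Phi_f$ there. We have $\Phi_{f(l+1)}\equiv\Phi_{fl}\,\phi\bmod z^{Q^l}$. So the matrices $\Phi_{fl}\,\phi^{-l}$ converge to a matrix $Y_0\in\GL_r(\cO[[z]])$, with $Y_0\equiv\Phi_{fl}\,\phi^{-l}\bmod z^{Q^l}$. For $j<Q^l$, the coefficient of $z^j$ in $nY_0$ is therefore
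\begin{equation}\label{extract}
\ev\bigl(\kappa^{fl}(z^{Q^l-1-j}n)\bigr)\,\phi^{-l}.
\end{equation}
The case $j=0$, $l=1$ gives $\ev(un)=\ev(n)\phi$. As $\phi^{j!}\to1$, we get $\ev\circ\,\pi=\ev$. In particular $W\ne0$. Since $V_i$ is irreducible, Lemma \ref{density} gives the density statement.

Let $\fp\subset B\otimes k'$ be the ideal of $\xi$. The kernel of $\ev$ on $N[1/\varpi]$ is $\fp N[1/\varpi]$, and $\fp N_F$ spans a dense subspace of it. So the kernel of $\ev$ on $W[1/\varpi]$ is spanned by $\pi(\fp N_F)$, which lies in $W_F$. It follows that $\ev(W_F)$ is an $F$-form of $F_v^r$. It is stable under $\phi$, because $W_F$ is stable under $u$. Choose $g\in\GL_r(F_v)$ with $\ev(W_F)g=F^r$, and put
\[Y=Y_0\,g,\qquad\phi'=g^{-1}\phi g\in\GL_r(F).\]

We may assume that $n=wn_0$, with $n_0\in W_F$. Given $j$, let $l\ge1$ be minimal with $j<Q^l$. The monomial $w'=\kappa^{fl}\circ z^{Q^l-1-j}\circ w$ has size $O(h(j))$, and \eqref{extract} gives
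\[\iota_j(n)=\ev(\pi w'\pi\,n_0)\,g\,\phi'^{\,-l}.\]
Since $l=O(h(j))$, the result follows from Proposition \ref{form}.
\end{proof}

\subsection{Application to rational representations}
\subsubsection{The rank of $N_F$}
\begin{prop}\label{rank}
Any $r+1$ elements of $N_F$ are linearly dependent over $B\otimes F$.
\end{prop}
\begin{proof}
Let $n_0,\dots,n_r\in N_F$. After scaling, we may assume that they lie in $N$. By \eqref{contract} and \eqref{Wgrowth}, their degrees modulo $\varpi^m$ are bounded by a subexponential function $\eta_1(m)$. Let $\fe$ be a divisor of positive degree for which Proposition \ref{taylor} holds for all of them.

Let $\Delta$ be a large integer, and put
\[J_0=\bigl\lfloor(1+\tfrac1{2r})e\Delta\bigr\rfloor,\qquad H=4r\,h(J_0).\]
We look for $b_0,\dots,b_r\in B_\Delta\otimes\sL(H\fe)$, not all zero, such that $n=\sum b_an_a$ satisfies $\iota_j(n)=0$ for $j<J_0$. The Taylor coefficients of elements of $B$ are constants, so
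\begin{equation}\label{coeff}
\iota_j(n)\in\sL\bigl((H+h(j))\fe\bigr)^r\quad\text{for all }j.
\end{equation}
As a linear system over $k$, this has $(r+1+o(1))\,e\Delta H\deg\fe$ unknowns. The number of equations is at most
\[\bigl((r+\tfrac12)(1+\tfrac1{4r})+o(1)\bigr)\,e\Delta H\deg\fe.\]
As $(r+\frac12)(1+\frac1{4r})\le r+\frac78$, there is a non-zero solution when $\Delta$ is large.

We claim that $n=0$. If not, let $J\ge J_0$ be the least index with $\iota_J(n)\ne0$. Since $Y$ is invertible, $n$ vanishes to order $J$ at $\xi$. We have $H\le4r\,h(J)$. So by \eqref{coeff} and \eqref{liouville}, there is an integer $c\ge1$, independent of $\Delta$, with the following properties:
\begin{itemize}
\item some coordinate of $\iota_J(n)$ has valuation at most $c\,h(J)$;
\item the vector $n'=\varpi^{c\,h(J)}n$ lies in $N$;
\item the matrix $\varpi^cY$ has its entries in $\cO[[z]]$.
\end{itemize}

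Put $m=4c\,h(J)$. Modulo $\varpi^m$, the vector $n'$ has degree at most $\Delta+\eta_1(m)$. Here $\eta_1(m)=J^{o(1)}$, because $m=O(\log J)$. Since $J\ge J_0$, we get $e(\Delta+\eta_1(m))<J$ when $\Delta$ is large. But a non-zero element of $B_{\Delta'}\otimes k'$ vanishes to order at most $e\Delta'$ at $\xi$. Applying this to the coordinates of $n'$ in a $k'$-basis of $(\cO/\varpi^m)^r$, we obtain $n'\in\varpi^mN$. So every coordinate of $\iota_J(n)$ has valuation at least $3c\,h(J)-c>c\,h(J)$. This is a contradiction.
\end{proof}

\subsubsection{Construction of the $\tau$-sheaf}\label{sheaf}
By density, $N_F$ contains a basis $n_1,\dots,n_r$ of the space $\hK^r$ of row vectors. By Proposition \ref{rank}, every $n\in N_F$ can be written uniquely as
\[n=\sum_ac_a(n)\,n_a,\qquad c_a(n)\in\cK.\]
By the \emph{poles} of $n$ we mean the poles in $X(\ol F)$ of the rational functions $c_a(n)$. Let $N_0$ be the $B\otimes F$-span of the $n_a$.

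\begin{lemma}\label{finite}
The $K\otimes F$-module $KN_F$ is finitely generated.
\end{lemma}
\begin{proof}
Let $\varphi$ be the Frobenius bijection of $X(\ol F)$. It satisfies $\sigma(g)(Z)=g(\varphi Z)$ for $g\in B\otimes F$.

We first locate the poles. The module $N_F$ is the smallest $\kappa$-stable $B\otimes F$-module which contains the spaces $\kappa(\theta^jW_F)$, $j<q$. Choose a non-zero $b\in B\otimes F$ which multiplies these spaces, and the vectors $\kappa(\theta^jn_a)$, into $N_0$. Then $b\,\kappa(N_0)\subset N_0$. Suppose that $b(Z)\ne0$ and that $n$ has no pole at $\varphi^{-1}Z$. There is a $g\in B\otimes F$ with $g(Z)\ne0$ and $\sigma(g)n\in N_0$. Hence $bg\,\kappa(n)=b\,\kappa(\sigma(g)n)\in N_0$, and $\kappa(n)$ has no pole at $Z$. So all poles of elements of $N_F$ lie in the forward orbits under $\varphi$ of the zeros of $b$. These form finitely many forward orbits under $\varphi^f$.

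Next, let $Z\in X(\ol F)$ be a point which does not lie in $X(\ol k)$. It defines a $k'$-linear embedding of $K\otimes k'$ in $\ol F$. Extend the absolute value attached to $\xi$ to an absolute value $|\cdot|$ on $\ol F$. It lies above a place of $F$. The point $Z$ lies in the residue disc of $\xi$, which $z$ identifies with the disc $|z|<1$, and $z(Z)\neq0$.

By Proposition \ref{taylor}, the coefficients of $nY$ have polynomial growth for $|\cdot|$, for every $n\in N_F$. So $nY$ converges on this disc. Let $\Theta\ne0$ be the determinant of the rows $n_aY$. By Cramer's rule, $\Theta\,c_a(n)$ is analytic on the disc, for all $n\in N_F$. This has two consequences. The order of a pole at $Z$ of an element of $N_F$ is bounded by the order of $\Theta$ at $Z$. And the points $\varphi^{fl}Z$, whose coordinates $z(Z)^{Q^l}$ are non-zero and tend to $0$, are not poles for large $l$.

Thus, outside $X(\ol k)$, the elements of $N_F$ have their poles in a fixed finite set, with bounded orders. Poles in $X(\ol k)$ are removed by multiplying by non-zero elements of $B$. Hence $KN_F\subset g^{-1}KN_0$ for some non-zero $g\in K\otimes F$. As $K\otimes F$ is noetherian, the lemma follows.
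\end{proof}

\begin{prop}\label{constituent}
If $p\nmid\mu_i$, then $V_i$ is geometric.
\end{prop}
\begin{proof}
Consider the module of column vectors
\[M=\{y\in\hK^r:n\cdot y\in K\otimes F\text{ for all }n\in N_F\}.\]
By Proposition \ref{rank} and Lemma \ref{finite}, it is the dual of the projective $K\otimes F$-module $KN_F$, which has rank $r$. Moreover $M\otimes_{K\otimes F}\hK=\hK^r$.

For $y\in M$ and $n\in N_F$, formula \eqref{adjoint} gives
\[C(\theta^jn\cdot\tau y)=\kappa(\theta^jn)\cdot y\in K\otimes F\quad\text{for all }j.\]
By \eqref{inversion}, $n\cdot\tau y\in K\otimes F$. So $M$ is stable under $\tau$. In the standard basis of $\hK^r$, the matrix of $\tau$ is the Frobenius matrix of $V_i$. Hence $M$ is a $\tau$-sheaf which is \'etale at $v$, and $V_v(M)\cong V_i$.
\end{proof}

\subsubsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{main}]
The conditions are necessary by Corollary \ref{necessary}. For the converse, we use induction on the dimension of $V\ne0$. Write
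\[V=V'\oplus(V'')^{\oplus p},\qquad V'=\bigoplus_{p\nmid\mu_i}V_i^{\oplus\mu_i}.\]
By Proposition \ref{constituent}, $V'$ is geometric. After enlarging $F$, it is therefore rational. So the $p$-th powers of almost all the Frobenius polynomials of $V''$ lie in $F[T]$, and $V''$ is rational over $F^{1/p}$. It is bounded and has subexponential ramification, because it is a subrepresentation of $V$. Since $\dim V''<\dim V$, it is geometric by induction. Hence $V$ is geometric.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An1}\textsc{G. W. Anderson}: $t$-motives, Duke Math. J. \textbf{53} (1986), 457--502.
\bibitem{An2}\textsc{G. W. Anderson}: An elementary approach to $L$-functions mod $p$, J. Number Theory \textbf{80} (2000), 291--303.
\bibitem{Bo}\textsc{G. B\"ockle}: Algebraic Hecke characters and compatible systems of mod $p$ Galois representations over global fields, Manuscripta Math. \textbf{140} (2013), 303--331.
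\bibitem{BP}\textsc{G. B\"ockle, R. Pink}: Cohomological theory of crystals over function fields, EMS Tracts in Mathematics \textbf{9} (2009).
\bibitem{Ch}\textsc{G. Christol}: Ensembles presque p\'eriodiques $k$-reconnaissables, Theoret. Comput. Sci. \textbf{9} (1979), 141--145.
\bibitem{Dw}\textsc{B. Dwork}: On the rationality of the zeta function of an algebraic variety, Amer. J. Math. \textbf{82} (1960), 631--648.
\bibitem{Go}\textsc{D. Goss}: Can a Drinfeld module be modular?, J. Ramanujan Math. Soc. \textbf{17} (2002), 221--260.
\bibitem{He}\textsc{G. Henniart}: Repr\'esentations $\ell$-adiques ab\'eliennes, S\'eminaire de Th\'eorie des Nombres, Paris 1980--81, Progr. Math. \textbf{22} (1982), 107--126.
\bibitem{Hi}\textsc{H. Hida}: Iwasawa modules attached to congruences of cusp forms, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 231--273.
\bibitem{Ka}\textsc{N. Katz}: $p$-adic properties of modular schemes and modular forms, Lecture Notes in Math. \textbf{350} (1973), 69--190.
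\bibitem{Kh}\textsc{C. Khare}: Compatible systems of mod $p$ Galois representations and Hecke characters, Math. Res. Lett. \textbf{10} (2003), 71--83.
\bibitem{KLR}\textsc{C. Khare, M. Larsen, R. Ramakrishna}: Constructing semisimple $p$-adic Galois representations with prescribed properties, Amer. J. Math. \textbf{127} (2005), 709--734.
\bibitem{La}\textsc{L. Lafforgue}: Chtoucas de Drinfeld et correspondance de Langlands, Invent. Math. \textbf{147} (2002), 1--241.
\bibitem{MR}\textsc{B. Mazur, L. Roberts}: Local Euler characteristics, Invent. Math. \textbf{9} (1970), 201--234.
\bibitem{Se1}\textsc{J.-P. Serre}: Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques, Publ. Math. IH\'ES \textbf{12} (1962), 69--85.
\bibitem{Se2}\textsc{J.-P. Serre}: Abelian $\ell$-adic representations and elliptic curves, Benjamin (1968).
\bibitem{TW}\textsc{Y. Taguchi, D. Wan}: $L$-functions of $\varphi$-sheaves and Drinfeld modules, J. Amer. Math. Soc. \textbf{9} (1996), 755--781.
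\bibitem{Wa}\textsc{D. Wan}: Meromorphic continuation of $L$-functions of $p$-adic representations, Ann. of Math. \textbf{143} (1996), 469--498.
\end{thebibliography}
\end{document}
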